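\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_{\mathrm f}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\RH}{\mathrm H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ri}{\mathrm i}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

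\begin{document}

\title[Period relations on metaplectic groups]{Period Relations for Rankin-Selberg convolutions on metaplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F67; Secondary 11F68, 11F75}
\keywords{Multiple Dirichlet series, metaplectic group, Rankin-Selberg convolution, modular symbol, Eisenstein cohomology}

\begin{abstract}
The Rankin-Selberg convolutions of Borel Eisenstein series on the $n$-fold covers of $\GL(m+1)\times\GL(m)$ are multiple Dirichlet series of power residue symbols. We prove that their values at generic, sufficiently regular balanced points are algebraic multiples of an explicit power of $\pi$, over any number field that contains a CM field and the $n$-th roots of unity. The main tool is a rationality theorem for modular symbols of non-cuspidal classes, valid for general reductive pairs and for noncongruence subgroups.
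\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deligne's conjecture (\cite{D}) says that the critical values of a motivic L-function are algebraic up to a period. For Rankin-Selberg L-functions, statements of this kind are obtained from modular symbols. See \cite{KMS,LLS} for $\GL_{m+1}\times\GL_m$, and the work of Jin, Li, Liu and Sun \cite{JLLS} for $\GL_m\times\GL_m$ over fields containing a CM field. These works rely on two features. One of the two representations is cuspidal, so that its cohomology class has compact support. Whittaker models are unique, so that the integral is an Euler product. We show in this paper that algebraicity survives when both features are lost.

This is the situation for Eisenstein series on metaplectic groups (\cite{KP}). Their Mellin transforms and Whittaker coefficients are multiple Dirichlet series whose coefficients are not multiplicative. Such series are generating functions for families of twisted L-values, and their analytic theory has been studied extensively; see \cite{GH,FHL} for two variables and \cite{BBF,CG,Sa} for more. Over function fields the series of \cite{FHL} are rational functions (\cite{CM}). Over number fields we have found no algebraicity theorem for their values in the literature. We prove one for covers of every degree and groups of every rank.

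\subsection{Kubota symbols and Dirichlet series}

Fix integers $m,n\geq1$. Let $F$ be a number field of degree $2r$ that contains a CM field and the group $\mu_n$ of $n$-th roots of unity. Write $\CO$ for its ring of integers, $\Af$ for its finite ad\`eles, and $E\subset\C$ for its Galois closure. We fix an embedding $\mu_n\subset E^\times$. Let $\Phi$ be a CM type of $F$ lifted from a CM subfield, and put
\[
\psi(a):=\prod_{\sigma\in\Phi}\sigma(a),\qquad |a|:=\mathrm N_{F/\Q}(a)=\psi(a)\overline{\psi(a)}\qquad(a\in F^\times).
\]

Let $\ff\subset\CO$ be generated by a rational integer that is at least $3$ and divisible by $n^3$. Set $\CO_\ff:=1+\ff$ and $U_\ff:=\CO_\ff\cap\CO^\times$. For $u\in U_\ff$, the number $\psi(u)$ is a root of unity congruent to $1$ modulo $\ff$, so it equals $1$. Elements of $\CO_\ff$ are local $n$-th powers at the places dividing $n$. Hence the $n$-th power residue symbol satisfies
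\begin{equation}\label{rec}
\leg ab=\leg ba,\qquad \leg ua=1\qquad(a,b\in\CO_\ff\text{ coprime},\ u\in\CO^\times).
\end{equation}

Denote by $\Gamma_j\subset\GL_j(\CO)$ the principal congruence subgroup of level $\ff$. By Kubota \cite{Ku} and Bass, Milnor and Serre \cite{BMS}, there are homomorphisms $\kappa:\Gamma_j\to\mu_n$ that are compatible with block embeddings, invariant under conjugation by $\GL_j(\CO)$, and trivial on triangular matrices, such that
\[
\kappa\begin{pmatrix}a&b\\c&d\end{pmatrix}=\leg ca\qquad\text{on }\Gamma_2\cap\SL_2(\CO).
\]
For $n,j\geq2$ the kernel of $\kappa$ is not a congruence subgroup.

Index the rows and columns of $\GL_{m+1}$ by $0,\dots,m$, and embed $\GL_m$ by $h\mapsto\mathrm{diag}(1,h)$. Write $[i_1,\dots,i_j]$ for the minor on the rows $i_1,\dots,i_j$ and the first $j$ columns. Put
\[
\Delta_{2j-1}:=[0,\dots,j-1],\quad \Delta_{2j}:=[1,\dots,j]\quad(1\leq j\leq m),\qquad \Delta_{2m+1}:=\det.
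\]
These functions are left invariant under the lower unitriangular group $N^-\subset\GL_m$, and right invariant under the upper unitriangular group $N^+\subset\GL_{m+1}$. Let $\xi$ be the matrix with entries $1$ on the diagonal and the subdiagonal, and $0$ elsewhere. Then $\Delta_i(\xi)=1$ for all $i$. For $a\in\CO_\ff^{2m}$ define
\[
c(a):=\sum_g\kappa(\xi^{-1}g),
\]
where $g$ runs over the classes in $(N^-\cap\Gamma_m)\backslash\xi\Gamma_{m+1}/(N^+\cap\Gamma_{m+1})$ with $\det g=1$ and $\Delta_i(g)=a_i$ for $i\leq 2m$. We will see in Section \ref{sec:gl} that this sum is finite and depends only on the $a_i$ modulo $U_\ff$, and that
\begin{equation}\label{chain}
c(a)=\leg{a_1}{a_2}\leg{a_2}{a_3}^{-1}\leg{a_3}{a_4}\cdots\leg{a_{2m-1}}{a_{2m}}
\end{equation}
if the $a_i$ are pairwise coprime. For positive integers $k=(k_1,\dots,k_{2m})$, set
\[
Z(s,k):=\sum_{a\in(\CO_\ff/U_\ff)^{2m}}\frac{c(a)}{\psi(a_1)^{k_1}\cdots\psi(a_{2m})^{k_{2m}}\,|a_1\cdots a_{2m}|^{s}}.
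\]
The series converges absolutely when $k_i/2+\Re(s)>1$ for all $i$.

\subsection{The main theorem}

Put $e_p:=k_{p+1}+\dots+k_{2m}$ for $0\leq p\leq2m$.

\begin{thm}\label{main}
Assume that
\begin{itemize}
\item[(a)] $k_i+k_{i+1}\geq m+4$ for $1\leq i<2m$;
\item[(b)] $\sum_{p\in S}e_p\neq\sum_{p\in S'}e_p$ whenever $S$ is a set of even indices, $S'$ is a set of odd indices, and $\#S=\#S'>0$.
\end{itemize}
Then $Z(s,k)$ continues meromorphically to a half-plane $\Re(s)>-\epsilon$ with $\epsilon>0$, it is holomorphic at $s=0$, and
\[
(2\pi\ri)^{\frac{rm(m-1)}{2}}\cdot Z(0,k)\in E.
\]
\end{thm}

Condition (b) excludes finitely many hyperplanes. It is empty for $m=1$, and it reads $k_1\neq k_4$ for $m=2$. Since $Z(0,k)\to1$ as $\min_ik_i\to\infty$, the values are nonzero for large $k$.

When $m=1$ we have $c(a_1,a_2)=0$ unless $a_1$ and $a_2$ are coprime. Up to a Hecke L-factor and a sieving by ray classes, $Z$ is then the double Dirichlet series of Friedberg, Hoffstein and Lieman \cite{FHL}. For $F=\Q(\sqrt{-3})$ and the cubic symbol, the theorem says that
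\[
\sum_{\substack{a\equiv b\equiv1\ (\mathrm{mod}\ 27)\\(a,b)=1}}\leg ab\frac1{a^kb^l}\in\Q(\sqrt{-3})\qquad(k,l\geq3).
\]
The theorem also reaches central values. For $b\in\CO_\ff$, let $\mathrm L_b(s)$ be the entire continuation of the partial Hecke L-series $\sum_{a\in\CO_\ff/U_\ff}\leg ab\psi(a)^{-1}|a|^{-s}$. Its center is $s=0$.

\begin{cor}\label{central}
For every integer $k\geq4$,
\[
\sum_{b\in\CO_\ff/U_\ff}\frac{\mathrm L_b(0)}{\psi(b)^k}\in E.
\]
\end{cor}

Theorem \ref{main} is a case of a general statement, which we now formulate. Let $H\subset G$ be split connected reductive groups over $\Q$. Let $B=TN$ be a Borel subgroup of $G$ such that $T$ contains a maximal torus $T_H$ of $H$, and let $\rho$ be the half sum of the positive roots. We realize $G$ as a matrix group, and assume that $T$ is diagonal and that $G$ and $H$ are stable under transposition. Assume that $g_0\in G(\Q)$ is such that
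\[
H\times B\to G,\qquad(h,b)\mapsto hg_0b
\]
is an open immersion. Every character $\mu$ of $T$ then gives a rational function $\Delta_\mu(hg_0tu):=\mu(t)$ on $G$. We assume given a character $\delta$ such that $\Delta_\delta$ is regular and vanishes on the complement of $Hg_0B$. The pairs $(\GL_{m+1}\times\GL_m,\GL_m)$ and, for $m\geq3$, $(\SO_{m+1}\times\SO_m,\SO_m)$ are examples.

The nonzero weights of $T_H$ on the Lie algebra of $G$ cut $X_*(T_H)_\R$ into pointed cones. Denote by $\CL$ the finite set of primitive generators of their edges. We consider characters $\chi$ of $T$ that are
\begin{itemize}
\item \emph{balanced}: $\Delta_{\chi-2\rho}$ is regular on $G$;
\item \emph{sufficiently regular}: $\langle\chi,\alpha^\vee\rangle\geq\langle\rho,\beta^\vee\rangle+4$ for all positive roots $\alpha,\beta$;
\item \emph{generic}: $\langle\chi,w\lambda\rangle\neq0$ for all $\lambda\in\CL$ and all $w$ in the Weyl group of $G$.
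\end{itemize}

Let $\widetilde G$ be a topological central extension of $G(\Af)$ by $\mu_n$. We suppose given a splitting over $G(F)$ and a continuous splitting over $H(\Af)$ that agree on $H(F)$. The extension splits uniquely over unipotent subgroups (\cite[Appendix I]{MW}). Denote by $I_s$ the space of functions $\varphi:\widetilde G\to\C$ that are left invariant under an open subgroup and satisfy
\[
\varphi(\zeta gtu)=\zeta\,\psi(\chi(t))\,|\delta(t)|^s\,\varphi(g)\qquad(\zeta\in\mu_n,\ t\in T(F),\ u\in N(\Af)).
\]
The group $\widetilde G$ acts on it by left translation. Each $\varphi\in I_0$ extends to a flat section $\varphi_s\in I_s$ (see Section \ref{sec:rs}). Put
\[
\mathrm Z(\varphi_s):=\int_{H(\Af)}\varphi_s(hg_0)\,\mathrm dh,
\]
where open compact subgroups have rational volume for $\mathrm dh$.

\begin{thm}\label{general}
Let $\chi$ be balanced, sufficiently regular and generic. Let $\varphi\in I_0$ be $E$-valued, and assume that there is a finite place $v_0$ such that $\Delta_\delta(g_{v_0})\neq0$ whenever $\varphi(g)\neq0$. Then $\mathrm Z(\varphi_s)$ converges for $\Re(s)$ large, continues meromorphically to a half-plane $\Re(s)>-\epsilon$, and is holomorphic at $s=0$. Moreover,
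\[
(2\pi\ri)^{rb_H}\cdot\mathrm Z(\varphi_s)|_{s=0}\in E,
\]
where $b_H$ is the number of positive roots of $H$.
\end{thm}

When $n=m=1$, Theorem \ref{main} concerns quotients of Hecke L-values, and the method goes back to Harder (\cite{Har}). The local integrals over the open orbit for linear groups are studied in \cite{LLSS}. For $n>1$, local multiplicity one fails, and this method of reducing $Z$ to Hecke L-values is not available.

We should say what is not proved here. The theorems give no new case of Deligne's conjecture itself. They extend the algebraicity that it predicts to Dirichlet series to which no motive is attached. The regularity and genericity conditions come from our method, and we do not know whether they can be dropped. Unbalanced points are not treated.

\subsection{Eisenstein cohomology and modular symbols}

The proof has two main steps. The first is the rationality of Eisenstein classes for noncongruence subgroups (Theorem \ref{thm:Eis}). For congruence subgroups and regular coefficients, the cohomology is described in \cite{F,LS}. We use Harder's strategy of restricting to the boundary, but in place of Hecke eigenvalues we use the shape of the coefficient system, which rules out interior cohomology for every Levi subgroup other than $T$.

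The second step is Theorem \ref{thm:ms}. The product of two Eisenstein classes has no compact support, so its integral over the locally symmetric space of $H$ has no immediate topological meaning. Analytic regularizations of such integrals are given in \cite{IY,Z}. We show that the integral is rational whenever the constant terms vanish in the directions in which $H$ goes to infinity. This holds for general reductive pairs over $\Q$. A Hecke operator on $H$ then produces the required vanishing, in the spirit of the regularized Siegel-Weil formula (\cite{KR,I}).

\section{The Eisenstein cohomology}\label{sec:eis}

In this section $G$ is any split connected reductive group over $F$, with Borel subgroup $B=TN$ and set of simple roots $\Sigma$. Let $V=\otimes_{\sigma:F\to\C}V_\sigma$ be an irreducible algebraic representation of $G(F\otimes_\Q\C)$. It is defined over $E$. Write $\Lambda_\sigma$ for the sum of $\rho$ and the highest weight of $V_\sigma$. We assume that
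\begin{equation}\label{lop}
|\langle\Lambda_\sigma,\alpha^\vee\rangle|>|\langle\Lambda_{\bar\sigma},\beta^\vee\rangle|+2\qquad\text{for all $\sigma\in\Phi$ and all roots $\alpha,\beta$.}
\end{equation}
This condition is inherited by $V^\vee$. By Kostant's theorem, it is also inherited by the constituents of $\RH^*(\mathfrak u,V)$, viewed as representations of $M$, for every parabolic subgroup $P=MU$.

\subsection{The boundary cohomology}

Let $\Gamma\subset G(F)$ be a neat arithmetic subgroup, not necessarily a congruence subgroup. For $\theta\subset\Sigma$ put
\[
\CH_\theta:=\bigoplus_P\RH^*(\Gamma\cap P,V),
\]
where $P$ runs over the $\Gamma$-conjugacy classes of parabolic subgroups of type $\theta$. Thus $\CH_\Sigma=\RH^*(\Gamma,V)$. If $\Gamma_M$ is the image of $\Gamma\cap P$ in $M$, then
\begin{equation}\label{face}
\RH^*(\Gamma\cap P,V)=\RH^*(\Gamma_M,\RH^*(\mathfrak u,V)),
\end{equation}
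compatibly with restrictions to smaller parabolic subgroups (\cite[Theorem 2.7]{Sch}).

The constituents of $\RH^*(\mathfrak n,V)$ are indexed by tuples $(w_\sigma)$ of Weyl group elements. They have weight $(w_\sigma\Lambda_\sigma-\rho)$ and degree $\sum_\sigma l(w_\sigma)$. Grouping them according to
\[
\nu:=\frac1{2r}\sum_\sigma w_\sigma\Lambda_\sigma,
\]
we get a decomposition $\CH_\emptyset=\bigoplus_\nu\CH_\emptyset(\nu)$. It is the weight decomposition for the maximal $\Q$-split torus, so it is defined over $E$.

A constituent contributes only if $\Gamma_T$ acts trivially on it. By Dirichlet's unit theorem, we then have $w_\sigma\Lambda_\sigma+w_{\bar\sigma}\Lambda_{\bar\sigma}=2\nu$ for every $\sigma$. It follows from \eqref{lop} that $|\langle\nu,\alpha^\vee\rangle|>1$ for all roots $\alpha$, and that $\nu$ lies in the chamber of $w_\sigma\Lambda_\sigma$ for every $\sigma\in\Phi$.

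Let $\CH^-$ (resp. $\CH^+$) be the sum of the $\CH_\emptyset(\nu)$ with $\nu$ antidominant (resp. dominant). For antidominant $\nu$, the element $w_\sigma$ is the longest one for all $\sigma\in\Phi$. Hence $\CH^-$ vanishes in degrees less than
\[
d:=r\dim N,
\]
and in degree $d$ it embeds into the cohomology of the unipotent radicals.

\subsection{The Eisenstein map}

A class $x\in\CH_\emptyset(\nu)$ is represented, on each face, by a closed form that is invariant under the unipotent radical and pulled back along the geodesic action. Its norm grows with the exponent $\rho-\nu$. If $\nu$ is antidominant, then $\langle\rho-\nu,\alpha^\vee\rangle>2$ for all $\alpha\in\Sigma$. By Godement's criterion, the sum of the $\Gamma$-translates of these forms converges absolutely. It defines a class $\Eis(x)\in\RH^*(\Gamma,V)$.

The restriction of $\Eis(x)$ to a face is represented by its constant term (\cite[Satz 1.10]{Sch}). By Langlands' formula for the constant term (\cite{La}), its image in $\CH_\emptyset$ lies in
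\begin{equation}\label{ct}
x+\sum_{w\neq1}\CH_\emptyset(w\nu).
\end{equation}

\begin{thm}\label{thm:Eis}
Under the assumption \eqref{lop}, the map $\Eis:\CH^-\to\RH^*(\Gamma,V)$ is bijective and defined over $E$. In particular, $\RH^q(\Gamma,V)=0$ for $q<d$.
\end{thm}

\begin{proof}
By \eqref{ct}, restriction followed by the projection to $\CH^-$ is a left inverse of $\Eis$, and it is defined over $E$. It therefore suffices to prove that $\dim\RH^*(\Gamma,V)=\dim\CH^-$. We argue by induction on $\#\Sigma$, the case of a torus being trivial.

Let $\theta\subsetneq\Sigma$. Apply the induction hypothesis and \eqref{ct} to the right-hand side of \eqref{face}. We find that $\CH_\theta$ embeds into $\CH_\emptyset$. Its image is spanned by elements of $x+\sum_{1\neq w\in W_\theta}\CH_\emptyset(w\nu)$, one for each $x\in\CH_\emptyset(\nu)$ with
\[
\theta\subset\Sigma(\nu):=\{\alpha\in\Sigma:\langle\nu,\alpha^\vee\rangle<0\}.
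\]
Here $\langle w\nu,\rho^\vee\rangle>\langle\nu,\rho^\vee\rangle$. So if we filter $\CH_\emptyset$ by the value of $\langle\nu,\rho^\vee\rangle$, then
\[
\mathrm{gr}\,\CH_\theta=\bigoplus_{\nu:\ \theta\subset\Sigma(\nu)}\CH_\emptyset(\nu).
\]

Let $Y$ be the locally symmetric space of $\Gamma$ of finite volume, and $\partial Y$ its Borel-Serre boundary. The first page of the Mayer-Vietoris spectral sequence for $\RH^*(\partial Y,V)$ is the complex formed by the $\CH_\theta$ with $\theta\subsetneq\Sigma$. In the associated graded complex, $\CH_\emptyset(\nu)$ is tensored with the complex of all subsets $\theta\subset\Sigma(\nu)$ other than $\Sigma$. The latter has one-dimensional cohomology if $\Sigma(\nu)$ is $\emptyset$ or $\Sigma$, and is exact otherwise. Thus
\begin{equation}\label{upper}
\dim\RH^*(\partial Y,V)\leq\dim\CH^-+\dim\CH^+.
\end{equation}

By \eqref{lop}, the restriction of $V$ to the derived group is not isomorphic to its conjugate dual. Hence no unitary representation has cohomology with coefficients in $V$ (\cite[II.6.12]{BW}), and there is no nonzero square integrable harmonic form. The map $\RH_{\mathrm c}^*(Y,V)\to\RH^*(Y,V)$ is therefore zero. By Poincar\'e duality,
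\[
\dim\RH^*(\partial Y,V)=\dim\RH^*(\Gamma,V)+\dim\RH^*(\Gamma,V^\vee).
\]
The first term on the right is at least $\dim\CH^-$. The second is at least $\dim\CH^+$, because Poincar\'e duality on the compact Borel faces identifies the space $\CH^-$ for $V^\vee$ with the dual of $\CH^+$. In view of \eqref{upper}, both bounds are equalities.
\end{proof}

\section{Modular symbols for non-cuspidal classes}\label{sec:ms}

In this section $H\subset G$ are arbitrary connected reductive groups over $\Q$ such that no nontrivial split torus of $H$ is central in $G$, and $E$ is any subfield of $\C$. Let $K$ be a maximal compact subgroup of $G(\R)$ containing one of $H(\R)$. Put
\[
X_H:=H(\R)/(K\cap H(\R))\subset X:=G(\R)/K,\qquad d:=\dim X_H,
\]
and orient $X_H$. Let $V$ be an algebraic representation of $G$ over $E$, and $\ell\in V^\vee$ an $H$-invariant functional.

Let $I$ be an $E[G(\Q)]$-module in which every vector is fixed by an arithmetic subgroup. For a parabolic $\Q$-subgroup $P$ with unipotent radical $U_P$, denote by $I[P]$ the span of the vectors $uf-f$ with $u\in U_P(\Q)$ and $f\in I$. A cocharacter $\lambda$ defines a parabolic subgroup $P(\lambda)$ of $G$. We say that $f\in I$ is \emph{$H$-cuspidal} if $f\in I[P(\lambda)]$ for every nontrivial $\Q$-cocharacter $\lambda$ of $H$.

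\begin{thm}\label{thm:ms}
Let $\CE$ be an $E$-linear $G(\Q)$-equivariant map from $I$ to the space of $V_\C$-valued $d$-forms of uniform moderate growth on $X$. Let $f\in I$ be $H$-cuspidal, and let $\Gamma_H\subset H(\Q)\cap H(\R)^\circ$ be a torsion-free arithmetic subgroup fixing $f$. Then
\begin{equation}\label{symbol}
\int_{\Gamma_H\backslash X_H}\ell(\CE(f))
\end{equation}
converges absolutely. Assume further that, for every arithmetic subgroup $\Gamma\subset G(\Q)$,
\begin{itemize}
\item $\RH^q(\Gamma,V)=0$ for $q<d$;
\item for all $f'\in I^\Gamma$, the form $\CE(f')$ is closed and its class lies in $\RH^d(\Gamma,V)$.
\end{itemize}
Then \eqref{symbol} belongs to $E$.
\end{thm}

\subsection{Deep subsets}

Realize $X$ as a closed semi-algebraic manifold of positive definite matrices, and put $\|x\|:=\mathrm{tr}(x)+\mathrm{tr}(x^{-1})$. Let $P$ be a proper parabolic $\Q$-subgroup. For a minimal one $P_0\subset P$, a maximal split torus $S\subset P_0$, and $\epsilon>0$, let $A(P_0,P,\epsilon)$ be the set of $a\in S(\R)^\circ$ such that
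\[
\log\alpha(a)\geq0\ \text{ for all roots $\alpha$ of $U_{P_0}$},\qquad\log\beta(a)\geq\epsilon|\log a|\ \text{ for all roots $\beta$ of $U_P$}.
\]
A subset of $X$ is \emph{$P$-deep} if it lies in a finite union of sets $A(P_0,P,\epsilon)\Omega$ with $\Omega\subset X$ compact. For $a$ as above and $u$ in a compact subset of $U_{P_0}(\R)$, the element $a^{-1}ua$ stays bounded. So the choice of $S$ in $P_0$ does not matter, and $P$-deep sets stay $P$-deep under multiplication by compact subsets of $U_P(\R)$. If $P'\subset P$, then $P'$-deep sets are $P$-deep, and $I[P]\subset I[P']$.

\begin{lem}\label{deep}
\textup{(i)} The intersection of a $P$-deep set and a $P'$-deep set is bounded, unless $P\cap P'$ is parabolic, in which case it is $(P\cap P')$-deep.

\textup{(ii)} Every Siegel set of $X_H$ is covered by finitely many closed semi-algebraic sets, each of which is $P(\lambda)$-deep for a nontrivial $\Q$-cocharacter $\lambda$ of $H$, or is compact.

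\textup{(iii)} If $f\in I[P]$, then $\CE(f)=O(\|x\|^{-M})$ on every $P$-deep set, for every $M$.
\end{lem}

\begin{proof}
(i) Any two minimal parabolic subgroups $P_0\subset P$ and $P_0'\subset P'$ contain a common $S$. A point of the intersection gives $a\in A(P_0,P,\epsilon)$ and $a'\in A(P_0',P',\epsilon)$ at bounded distance from each other. If $a'$ is large, then $\log\beta(a')\geq\frac\epsilon2|\log a'|$ for all roots $\beta$ of $U_P$. These roots are then positive for $P_0'$, which means that $P_0'\subset P$. Moreover $a'\in A(P_0',P\cap P',\epsilon/2)$.

(ii) A Siegel set lies in $S_H(\R)^\circ\Omega$, with $S_H$ a maximal split torus of $H$ and $\Omega$ compact and semi-algebraic. Assume that $S_H\neq1$, and choose $S\supset S_H$. The roots of $G$ cut the Lie algebra of $S_H$ into pointed rational cones. Such a cone, with generators $\lambda_1,\dots,\lambda_p$, lies in the closed positive chamber of some $P_0\subset\bigcap_jP(\lambda_j)$. On the subcone of the $\sum_it_i\lambda_i$ with $t_j\geq t_i\geq0$ for all $i$, every root $\beta$ of $U_{P(\lambda_j)}$ is at least $t_j\langle\beta,\lambda_j\rangle$. This subcone therefore gives a $P(\lambda_j)$-deep set.

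(iii) The constant term of $\CE(uf'-f')$ along $P$ is zero for $u\in U_P(\Q)$. On $A(P_0,P,\epsilon)\Omega$, a function of uniform moderate growth differs from its constant term by $O(\|a\|^{C}(\min_\beta\beta(a))^{-M})$ for all $M$. Here $C$ is fixed and $\beta$ runs over the roots of $U_P$. See \cite[Chapter I]{HC} and \cite[I.2.10]{MW}.
\end{proof}

\subsection{A complex of chains}

Let $\CC$ be the complex of semi-algebraic chains in $X$ with coefficients in $E$ and closed, possibly non-compact, support (cf. \cite[Section 9.2]{KS}). Let $\CC^{\mathrm c}$ and $\CC(P)$ be the subcomplexes of chains with compact and with $P$-deep support. The complex $\CC^{\mathrm c}$ is a resolution of $E$. Define a complex of $G(\Q)$-modules
\[
\CD:=\CC^{\mathrm c}\otimes I+\sum_{P\neq G}\CC(P)\otimes I[P]\ \subset\ \CC\otimes I.
\]

\begin{lem}\label{acyclic}
For every $P$, we have $\RH_*(U_P(\Q),I[P]\otimes V^\vee)=0$.
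\end{lem}

\begin{proof}
Since $U_P$ acts unipotently on $V^\vee$, we may assume that $V$ is trivial. Let $L$ be a lattice in $U_P(\Q)$. As an $L$-module, $I[P]$ is a sum of irreducible representations of finite quotients. By Nomizu's theorem, every subgroup of finite index in $L$ has the same rational homology as $L$. So the nontrivial summands have no homology, and $\RH_*(L,I[P])=\RH_*(L,E)\otimes I[P]_L$. Every element of $I[P]$ has zero average over a sufficiently large lattice, so $\varinjlim_LI[P]_L=0$. The lemma follows by passing to the limit.
\end{proof}

\begin{prp}\label{iso}
The inclusion $\CC^{\mathrm c}\otimes I\subset\CD$ induces an isomorphism
\[
\RH_*(G(\Q),I\otimes V^\vee)\xrightarrow{\sim}\RH_*(G(\Q),\CD\otimes V^\vee),
\]
where the right-hand side is hyperhomology.
\end{prp}

\begin{proof}
For $j\geq1$, define $\CD_j$ in the same way as $\CD$, using only the $P$ of parabolic rank at least $j$. Put
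\[
\CQ(P):=\CC(P)\Big/\Big(\CC^{\mathrm c}+\sum_{P'\subsetneq P}\CC(P')\Big).
\]
Chains can be cut along semi-algebraic subsets. So by Lemma \ref{deep}(i), the direct sum of the $\CQ(P)$ with $P$ of rank $j$ embeds into the quotient of $\CC$ by $\CC^{\mathrm c}$ and all $\CC(P')$ with $P'$ of larger rank. Hence
\[
\CD_j/\CD_{j+1}=\bigoplus_{\mathrm{rank}\,P=j}\CQ(P)\otimes I[P].
\]
By Shapiro's lemma and the Hochschild-Serre spectral sequence, it suffices to show that $\CQ(P)\otimes I[P]\otimes V^\vee$ has no $U_P(\Q)$-hyperhomology. For $u\in U_P(\Q)$, the homotopy $(t,x)\mapsto\exp(t\log u)x$ is proper and semi-algebraic. Its prism operator preserves $\CC^{\mathrm c}$ and $\CC(P')$ for all $P'\subset P$. Thus $U_P(\Q)$ acts trivially on the homology of $\CQ(P)$, and Lemma \ref{acyclic} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ms}}

The parts of a semi-algebraic chain on which $\|x\|\leq R$ or $\|x\|=R$ have volume bounded by a power of $R$. By Lemma \ref{deep}(iii), the formula
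\[
c\otimes f'\otimes\ell'\mapsto\int_c\ell'(\CE(f'))
\]
therefore defines a $G(\Q)$-invariant functional on the degree $d$ part of $\CD\otimes V^\vee$, and the integrals converge absolutely.

By reduction theory (\cite{Bo}), there is a semi-algebraic set $\mathfrak F$ of representatives for $\Gamma_H\backslash X_H$ that lies in a finite union of Siegel sets. Every Siegel set meets only finitely many translates of $\mathfrak F$. Let $\CC^H$ be the complex of chains in $X_H$ supported in finite unions of Siegel sets. Since $f$ is $H$-cuspidal, Lemma \ref{deep}(ii) gives a $\Gamma_H$-equivariant map
\[
\CC^H\to\CD\otimes V^\vee,\qquad c\mapsto c\otimes f\otimes\ell.
\]
Taking $c=[\mathfrak F]$ proves the convergence of \eqref{symbol}.

Now make the two further assumptions. By Stokes' theorem on $\|x\|\leq R$ with $R\to\infty$, the functional vanishes on boundaries. It thus induces a map
\[
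\CP:\RH_d(G(\Q),\CD\otimes V^\vee)\to\C.
\]
Cutting along the translates of $\mathfrak F$ shows that the terms of $\CC^H$ are free $E[\Gamma_H]$-modules. The chain $[\mathfrak F]$ is a cycle in the coinvariants, so it defines a class in $\RH_d(\Gamma_H,\CC^H)$. The value of $\CP$ on the image of this class is \eqref{symbol}.

By Proposition \ref{iso}, it remains to see that $\CP$ is $E$-valued on $\RH_d(G(\Q),I\otimes V^\vee)$. Resolve $I$ by direct sums of modules $E[G(\Q)/\Gamma]$ with $\Gamma$ arithmetic. Since $\RH_q(\Gamma,V^\vee)=0$ for $q<d$, the resulting spectral sequence shows that $\RH_d(G(\Q),I\otimes V^\vee)$ is spanned by the images of the spaces $I^\Gamma\otimes\RH_d(\Gamma,V^\vee)$. On $f'\otimes y$, the value of $\CP$ is the pairing of $y$ with the class of $\CE(f')$. This lies in $E$. \qed

\section{Modular symbols and special values}\label{sec:val}

We return to the setting of Theorem \ref{general}. Section \ref{sec:ms} will be applied to the restrictions of scalars of $G_F$ and $H_F$. Note that $\dim X_H=r\dim H=r\dim N=d$.

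\subsection{Rankin-Selberg integrals}\label{sec:rs}

For a finite place $v$, let $K_v=G(\CO_v)$ be defined by a Chevalley model adapted to $T$. For $\mu\in X^*(T)_\R$ and $g\in K_vtN(F_v)$, put $\|g\|_{\mu,v}:=|\mu(t)|_v$. Write $\|g\|_\mu$ for the product over all finite places. The flat section through $\varphi\in I_0$ is
\[
\varphi_s(g):=\varphi(g)\|g\|_\delta^{-s}.
\]
By the finiteness of class numbers, we have
\[
|\varphi_s(g)|\ll\|g\|_{\tau}^{-1},\qquad\text{where}\quad\tau:=\chi/2+\Re(s)\delta.
\]
Let $C\subset X^*(T)_\R$ be the cone generated by the characters $\mu$ with $\Delta_\mu$ regular.

\begin{lem}\label{conv}
If $\tau-2\rho\in C+\epsilon\delta$ for some $\epsilon>0$, then $\mathrm Z(\varphi_s)$ converges absolutely. This is the case when $\Re(s)$ is large.
\end{lem}

\begin{proof}
Give $H(\CO_v)$ volume $1$. Expressing the $K_v$-invariant measure of the flag variety on the open orbit gives
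\[
\int_{H(F_v)}\|hg_0\|_{\tau,v}^{-1}\,\mathrm dh=c_v^{-1}\int_{K_v}|\Delta_{\tau-2\rho}(k)|_v\,\mathrm dk.
\]
The integrand on the right is bounded. For almost all $v$, the constant $c_v=1+O(q_v^{-1})$ is the volume of the set on which $\Delta_\delta$ is a unit. The integrand is then $1$ on this set and at most $q_v^{-\epsilon}$ off it. So the local integral is $1+O(q_v^{-1-\epsilon})$, and the product converges. The last assertion holds because $\Delta_{\mu+j\delta}$ is regular for any given $\mu$ and all large $j$.
\end{proof}

\subsection{The archimedean period}

Let $V_0$ be the space of regular functions $p$ on $G$ with $p(gtu)=(\chi-2\rho)(t)p(g)$. It is an irreducible representation defined over $\Q$, with a rational lowest weight vector $v^-$ of weight $2\rho-\chi$. It contains the $H$-fixed vector $\Delta_{\chi-2\rho}$, so it carries a nonzero rational $H$-invariant functional $\ell_0$. Put
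\[
V:=\bigotimes_{\sigma\in\Phi}V_0,\qquad\ell:=\bigotimes_{\sigma\in\Phi}\ell_0,
\]
where $G(F)$ acts on the factor indexed by $\sigma$ through $\sigma$. Thus $V_{\bar\sigma}$ is trivial for $\sigma\in\Phi$. Since $\chi$ is sufficiently regular, $V$ satisfies \eqref{lop}.

Let $K_\C$ be the group of unitary matrices in $G(\C)$. Write the points of $G(\C)/K_\C$ as $uaK_\C$, with $u\in N(\C)$ and $a\in T(\R)^\circ$. Let $\mathrm du$ be an invariant holomorphic top form on $N(\C)$ defined over $\Q$. Consider the $V_0$-valued form
\[
\omega^\circ_s:=\delta(a)^{2s}\,(uv^-)\,\mathrm du.
\]
It is $N(\C)$-invariant, and it is closed when $s=0$. An element $t\in T(\C)$ multiplies it by $\chi(t)^{-1}(\delta(t)\overline{\delta(t)})^{-s}$. Denote by $\omega_s$ the exterior product of $r$ copies of $\omega_s^\circ$ on $X=\prod_{\sigma\in\Phi}G(\C)/K_\C$.

\begin{prp}\label{arch}
The integral $J(s):=\int_{X_H}\ell(g_0\omega_s)$ converges absolutely and is holomorphic for $\Re(s)>-\epsilon$, for some $\epsilon>0$. Moreover,
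\[
J(0)\in(2\pi\ri)^{rb_H}\cdot\Q^\times.
\]
\end{prp}

\begin{proof}
It suffices to treat one archimedean place. Identify the symmetric space of $H(\C)$ with the set of $y=hh^*$, $h\in H(\C)$. Let $\eta$ be an invariant holomorphic top form on $H$ defined over $\Q$. Put $g_0':={}^{\mathrm t}g_0^{-1}$. The equation
\[
g_0^{-1}yg_0'=utu^-\qquad(u\in N,\ t\in T,\ u^-\in{}^{\mathrm t}N)
\]
defines $u$ and $t$ as rational functions of $y\in H$ over $\Q$. If $hK_\C=g_0uaK_\C$ and $y=hh^*$, then it holds with the same $u$ and with $t=a^2$.

The $H$-orbit of $g_0'$ in $G/{}^{\mathrm t}B$ is open with trivial stabilizer. In particular $\ell_0(g_0'v^-)\neq0$. By the invariance of $\ell_0$, and by computing the Jacobian on $\mathfrak g/{}^{\mathrm t}\mathfrak b$, we get
\[
\ell_0(g_0uv^-)=\ell_0(g_0'v^-)\cdot(\chi-2\rho)(t),\qquad\mathrm du\in\Q^\times\cdot(2\rho)(t)\,\eta.
\]
So the integrand is a nonzero rational multiple of $\chi(a)^2\delta(a)^{2s}\eta$.

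Write $h^{-1}g_0=ka^{-1}u^{-1}$ with $k\in K_\C$. Then $\Delta_\mu(k)=\mu(a)$ for all $\mu$. Under $h\mapsto h^{-1}g_0B$, the form $(2\rho)(a)^2\,\eta\wedge\bar\eta$ becomes a $K_\C$-invariant volume form of the flag variety. By the Gindikin-Karpelevich formula, its total volume lies in $(2\pi\ri)^{\dim H}\Q^\times$. On the other hand, $\eta\wedge\bar\eta$ is a rational multiple of the product of the restrictions of $\eta$ to $H(\C)\cap K_\C$ and to the symmetric space. Since $H$ is split,
\[
\int_{H(\C)\cap K_\C}\eta\in(2\pi\ri)^{\dim H-b_H}\cdot\Q^\times.
\]
Therefore the integral is a nonzero rational multiple of
\[
(2\pi\ri)^{b_H}\int_{K_\C}|\Delta_{\chi-2\rho}(k)|^2\,|\Delta_\delta(k)|^{2s}\,\mathrm dk,
\]
where $\mathrm dk$ has mass $1$ and $|\cdot|$ is here the usual absolute value. This converges for $\Re(s)>-\epsilon$. At $s=0$, the integrand is the restriction of the regular function $\Delta_{\chi-2\rho}(k)\Delta_{\chi-2\rho}({}^{\mathrm t}k^{-1})$, which is defined over $\Q$. Its mean is its projection to the constants, so it is a positive rational number.
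\end{proof}

\subsection{The Eisenstein series}

For $f\in I_s$ define
\[
\CE_s(f):=\sum_{\gamma\in G(F)/B(F)}f(\gamma)\,\gamma\omega_s.
\]
The character $\delta$ is dominant. So after decreasing $\epsilon$, we have $\langle\tau,\alpha^\vee\rangle>2$ for all simple roots $\alpha$ when $\Re(s)>-\epsilon$. The series then converges absolutely to a form of uniform moderate growth, locally uniformly in $s$ for holomorphic families. The map $\CE_s$ is $G(F)$-equivariant, and every vector of $I_s$ is fixed by an arithmetic subgroup.

Let $I_E\subset I_0$ be the subspace of $E$-valued functions. The form $\omega_0$ corresponds to an $E$-rational $d$-cocycle of $\mathfrak n$, with $\nu=\rho-\chi/2$. For $f\in I_E$, the class of $\CE_0(f)$ is therefore $\Eis(x)$ for an $E$-rational $x\in\CH^-$. By Theorem \ref{thm:Eis}, the pair $(I_E,\CE_0)$ satisfies all the hypotheses of Theorem \ref{thm:ms}.

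Now fix $\varphi$ as in Theorem \ref{general}. Choose a neat open compact subgroup $K_H\subset H(\Af)$ that fixes every $\varphi_s$, and normalize $\mathrm dh$ so that it has volume $1$. Write $H(\Af)=\bigsqcup_jK_Hh_jH(F)$, and put $\Gamma_{H,j}:=H(F)\cap h_j^{-1}K_Hh_j$.

\begin{lem}\label{unfold}
Let $\Re(s)$ be large, and let $f$ be a $K_H$-fixed linear combination of $H(\Af)$-translates of $\varphi_s$. Then
\[
\sum_j\int_{\Gamma_{H,j}\backslash X_H}\ell(\CE_s(h_j^{-1}f))=J(s)\cdot\mathrm Z(f).
\]
\end{lem}

\begin{proof}
By the condition at $v_0$, the function $h_j^{-1}f$ vanishes on the points of $G(F)$ outside $H(F)g_0B(F)$. Hence
\[
\CE_s(h_j^{-1}f)=\sum_{\gamma\in H(F)}f(h_j\gamma g_0)\,\gamma g_0\omega_s.
\]
The $j$-th integral unfolds to $J(s)\sum_{\gamma\in\Gamma_{H,j}\backslash H(F)}f(h_j\gamma g_0)$. Lemma \ref{conv} and Proposition \ref{arch} justify the unfolding.
\end{proof}

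\subsection{A Hecke operator}

\begin{prp}\label{hecke}
There are a finite place $v$ and an entire family $z_s$, in a finite-dimensional subspace of the spherical Hecke algebra of $H(F_v)$, such that
\begin{itemize}
\item $z_s\varphi_s$ is $K_H$-fixed, and $hz_s\varphi_s$ is $H$-cuspidal for all $h\in H(\Af)$;
\item $z_0$ is $E$-valued, and its eigenvalue $\deg z_0$ on the trivial representation is nonzero.
\end{itemize}
\end{prp}

\begin{proof}
For $t\in T(\Af)$, write $t^{[2n]}$ for the $2n$-th power of any lift to $\widetilde G$. This is a homomorphism in $t$. If $t$ is central in a Levi subgroup, then $t^{[2n]}$ is central in its preimage. The group $\widetilde G$ is compact modulo the preimage of $B(\Af)$. So there is an ideal $\mathfrak a$ such that $\varphi$ is right invariant under $\mu(x)^{[2n]}$, for all cocharacters $\mu$ of $T$ and all $x\in\widehat\CO^\times$ with $x\equiv1\bmod\mathfrak a$. The functions in $I_s$ with this property form a $\widetilde G$-submodule $I_s'$ containing $\varphi_s$.

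By Chebotarev's theorem, we can choose a prime $v=(\varpi)$ with $\varpi\equiv1\bmod\mathfrak a$, over a rational prime $q$ that splits completely in $E$, such that $H(\CO_v)$ is hyperspecial and is a direct factor of $K_H$. The number $\psi(\varpi)$ has valuation $1$ at some primes of $E$ over $q$, and valuation $0$ at the others. Hence
\begin{equation}\label{irr}
\psi(\varpi)^j\notin q^\Z\qquad\text{for all }j\neq0.
\end{equation}
Let $\varpi_v$ be the image of $\varpi$ in $F_v$, viewed as an id\`ele. Then $\varpi/\varpi_v\in\widehat\CO^\times$ is congruent to $1$ modulo $\mathfrak a$. So right translation by $\mu(\varpi_v)^{[2n]}$ acts on $I_s'$ by the scalar
\[
c_\mu(s):=\psi(\varpi)^{2n\langle\chi,\mu\rangle}\,q^{2ns\langle\delta,\mu\rangle}.
\]

For $\lambda\in\CL$, let $R_\lambda$ be the space of coinvariants of $I_s'$ under $U_{P(\lambda)}(F_v)$. At the place $v$, the representation $I_s'$ is induced from the Borel subgroup. By the geometric lemma (\cite[Theorem 5.2]{BZ}), $R_\lambda$ has a finite filtration on whose graded pieces $\lambda(\varpi_v)^{[2n]}$ acts by scalars $q^jc_{w\lambda}(s)^{-1}$. Here $w$ is in the Weyl group of $G$, and $j\in\Z$ does not depend on $s$. For a large integer $A$, put
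\[
p_s(Y):=\prod_{\lambda\in\CL}\ \prod_w\ \prod_{|j|\leq A}\left(Y-q^jc_{w\lambda}(s)^{-1}\right)^A.
\]
The set $\CL$ is stable under the Weyl group of $H$. Let $z_s$ be the Hecke operator with Satake transform $\prod_{\lambda\in\CL}p_s(e^{2n\lambda})$. Only even cocharacters occur, so $z_0$ is $E$-valued. Its degree is a product of values of $p_0$ at integral powers of $q$. These are nonzero by \eqref{irr}, since $\chi$ is generic.

Sending $f\in I_s'$ to the function $h\mapsto[hf]\in R_\lambda$ gives an $H(F_v)$-map from $I_s'$ to the representation parabolically induced from $R_\lambda$, along $H\cap P(\lambda)$. On its spherical vectors, $z_s$ acts through its constant term along $H\cap P(\lambda)$. This constant term is a multiple of $p_s(e^{2n\lambda})$, and $e^{2n\lambda}$ acts by $\lambda(\varpi_v)^{[2n]}$ up to an integral power of $q$. So it acts by zero. Thus $hz_s\varphi_s$ has zero image in $R_\lambda$ for all $h\in H(F_v)$, and hence for all $h\in H(\Af)$.

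Since $U_{P(\lambda)}(F)$ is dense in $U_{P(\lambda)}(\Af)$, it follows that $hz_s\varphi_s\in I_s[P(\lambda)]$. The same then holds for the $H(F)$-conjugates of $\lambda$. Finally, every nontrivial cocharacter $\lambda'$ of $H$ over $F$ satisfies $P(\lambda')\subset P(\lambda)$ for one of these conjugates $\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

Put
\[
\CP(s):=\sum_j\int_{\Gamma_{H,j}\backslash X_H}\ell\big(\CE_s(h_j^{-1}z_s\varphi_s)\big).
\]
By Proposition \ref{hecke} and the first part of Theorem \ref{thm:ms}, the integrals converge for $\Re(s)>-\epsilon$. The estimate of Lemma \ref{deep}(iii) is locally uniform in $s$, so $\CP(s)$ is holomorphic there. The functional $\mathrm Z$ is $H(\Af)$-invariant. By Lemma \ref{unfold},
\[
\CP(s)=J(s)\cdot\deg z_s\cdot\mathrm Z(\varphi_s)
\]
for $\Re(s)$ large. Since $J(0)\deg z_0\neq0$, this gives the continuation and the holomorphy at $s=0$.

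The vectors $h_j^{-1}z_0\varphi$ lie in $I_E$. They are $H$-cuspidal in $I_E$, as one sees by applying an $E$-linear projection $\C\to E$ to the values of functions. Theorem \ref{thm:ms} gives $\CP(0)\in E$. The theorem now follows from Proposition \ref{arch}, because $\deg z_0\in E^\times$. \qed

\section{The case of $\GL(m+1)\times\GL(m)$}\label{sec:gl}

\subsection{The coefficients}

\begin{lem}\label{orbit}
Let $R$ be a commutative ring and $a\in R^{2m}\times R^\times$. Assume that the $a_i$ with $i$ odd are all units, or that the $a_i$ with $i$ even are all units. Then $N^-(R)\times N^+(R)$ acts simply transitively on the set of $g\in\GL_{m+1}(R)$ with $\Delta_i(g)=a_i$ for all $i$.
\end{lem}

\begin{proof}
In the first case the leading principal minors are units. So we can write, uniquely,
\[
g=u^-\begin{pmatrix}1&0\\x&1_m\end{pmatrix}tu^+,
\]
with $u^\pm\in N^\pm(R)$, $x\in R^m$, and $t$ diagonal. Then $\Delta_{2j-1}=t_0\cdots t_{j-1}$ and $\Delta_{2j}=\pm x_j\Delta_{2j-1}$, so $(t,x)$ corresponds bijectively to $a$. In the second case, move the row $0$ to the bottom and argue in the same way, with the last row in place of $x$.
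\end{proof}

\begin{prp}\label{coeff}
Formula \eqref{chain} holds when $a_1,\dots,a_{2m}\in\CO_\ff$ are pairwise coprime.
\end{prp}

\begin{proof}
By Lemma \ref{orbit} for $R=F$ and strong approximation for $N^-\times N^+$, the set of double cosets defining $c(a)$ is the product of its local analogues. Each of these has one element, by Lemma \ref{orbit} for $\CO_v$ and $\CO_v/\ff\CO_v$. It remains to compute one Kubota symbol.

Write $A_j:=\Delta_{2j-1}$, $B_j:=[0,\dots,j-2,j]$ and $C_j:=\Delta_{2j}$, with $A_0=C_0=1$. We claim that
\begin{equation}\label{kub}
\kappa(\gamma)=\prod_{j=1}^m\leg{B_j}{A_j}\leg{A_{j-1}}{A_j}^{-1}
\end{equation}
for every $\gamma\in\Gamma_{m+1}$ of determinant $1$ whose consecutive minors $A_j,A_{j+1}$ are coprime. Indeed, a common divisor of $A_1$ and $B_1$ divides $A_2$. So there is a matrix $\beta=\left(\begin{smallmatrix}A_1&x\\B_1&y\end{smallmatrix}\right)\in\Gamma_2$ of determinant $1$. Up to unitriangular factors, $\beta^{-1}\gamma$ equals $\mathrm{diag}(1,\gamma')$ with $\gamma'\in\Gamma_m$. We have $A_j(\gamma')=A_{j+1}$ for all $j$, and $B_j(\gamma')=B_{j+1}$ for $j\geq2$. If $m\geq2$, then $B_1(\gamma')=yB_2-xC_2$. The relation $A_1C_2\equiv B_1B_2\bmod A_2$ then gives $A_1B_1(\gamma')\equiv B_2\bmod A_2$. Since $\kappa(\gamma)=\leg{B_1}{A_1}\kappa(\gamma')$, the claim follows by induction on $m$.

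Passing from $\gamma$ to $g=\xi\gamma$ changes neither $A_j$ nor $B_j\bmod A_j$. For the minors of $g$, the Pl\"ucker relations give
\[
A_{j-1}C_j\equiv\pm C_{j-1}B_j\pmod{A_j}.
\]
So \eqref{kub} becomes $\kappa(\xi^{-1}g)=\prod_j\leg{C_j}{A_j}\leg{C_{j-1}}{A_j}^{-1}$. By \eqref{rec}, this is \eqref{chain}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $G=\GL_{m+1}\times\GL_m$, with $H=\GL_m$ embedded diagonally, $N=N^+\times N^-$, and $g_0=(\xi,1)$. View $\Delta_i$ as the function $(g_1,g_2)\mapsto\Delta_i(g_2^{-1}g_1)$ on $G$. It equals $\Delta_{\delta_i}$ for a character $\delta_i$ of $T$, and $\delta_1,\dots,\delta_{2m+1}$ form a basis of $X^*(T)$. In particular, multiplication by diagonal matrices shows that $c(a)$ depends only on the $a_i$ modulo $U_\ff$. By Lemma \ref{orbit}, $H\times B$ is identified with the open set where no $\Delta_i$ vanishes. We may thus take $\delta=\delta_1+\dots+\delta_{2m}$. Put
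\[
\chi:=\sum_{i=1}^{2m}k_i\delta_i=(e_0,e_2,\dots,e_{2m};\,-e_1,-e_3,\dots,-e_{2m-1}).
\]

We have $2\rho=\delta-m\delta_{2m+1}$, so $\chi$ is balanced. The values of $\chi$ on the simple coroots are the sums $k_i+k_{i+1}$, and $\langle\rho,\beta^\vee\rangle\leq m$. So (a) says that $\chi$ is sufficiently regular. The set $\CL$ consists of the nonzero vectors in $\{0,1\}^m$ and their negatives. So (b) says that $\chi$ is generic.

By \cite{BMS}, the completion of $\SL_{m+2}(F)$ with respect to the intersections of $\ker\kappa$ with congruence subgroups is a central extension of $\SL_{m+2}(\Af)$ by $\mu_n$. Pull it back to $\GL_{m+1}(\Af)$ by $g\mapsto\mathrm{diag}(g,\det g^{-1})$, and then to $\GL_m(\Af)$. Let $\widetilde G$ be the quotient of the product of these two covers by the diagonal $\mu_n$. It splits compatibly over $G(F)$ and $H(\Af)$.

Put $\Gamma:=\Gamma_{m+1}\times\Gamma_m$. The principal congruence subgroup of level $\ff$ in $G(\widehat\CO)$ has a lift $K^*\subset\widetilde G$ that is normalized by $G(\CO)$, such that $(\gamma_1,\gamma_2)\in\kappa(\gamma_1)\kappa(\gamma_2)^{-1}K^*$ for $(\gamma_1,\gamma_2)\in\Gamma$. Define
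\[
\varphi(\zeta xg_0tu):=\zeta\,\psi(\chi(t))\qquad(\zeta\in\mu_n,\ x\in K^*,\ t\in T(F),\ u\in N(\Af)),
\]
and extend $\varphi$ by zero. This is well defined, since $\kappa$ is trivial on triangular matrices and $\psi$ is trivial on $U_\ff$. It is an $E$-valued element of $I_0$, and it satisfies the support condition of Theorem \ref{general} at any $v_0\mid\ff$.

Give volume $1$ to the principal congruence subgroup $K_H\subset H(\widehat\CO)$ of level $\ff$. If $\varphi(hg_0)\neq0$, then the second component of $hg_0$ shows that $h\in K_HT_H(F)N^-(\Af)\subset K_HH(F)$. By strong approximation for $N$, the integral $\mathrm Z(\varphi_s)$ is therefore a sum over
\[
\Gamma_m\backslash\Gamma g_0/(\Gamma\cap B(F)).
\]
Suppose that $hg_0=(\gamma_1,\gamma_2)g_0tu$, with $h\in H(F)$, $(\gamma_1,\gamma_2)\in\Gamma$ and $tu\in B(F)$. Put $g:=\gamma_2^{-1}\gamma_1\xi$ and $a_i:=\Delta_i(g)$. Then $\delta_i(t)=a_i^{-1}$, so that
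\[
\varphi_s(hg_0)=\kappa(\xi^{-1}g)\prod_{i=1}^{2m}\psi(a_i)^{-k_i}|a_i|^{-s}.
\]
The characters $\delta_i$ identify $\Gamma\cap T(F)$ with $U_\ff^{2m+1}$. Hence
\[
\mathrm Z(\varphi_s)=Z(s,k).
\]
By Lemma \ref{conv}, the sum over the double cosets converges absolutely when $k_i/2+\Re(s)>1$ for all $i$. In particular each $c(a)$ is a finite sum. Since $b_H=m(m-1)/2$, Theorem \ref{main} follows from Theorem \ref{general}. \qed

\subsection{Proof of Corollary \ref{central}}

Take $m=1$ and the weights $(1,k)$. For $\Re(s)$ large,
\[
Z(s,(1,k))=\sum_{b\in\CO_\ff/U_\ff}\mathrm L_b(s)\,\psi(b)^{-k}\,|b|^{-s}.
\]
By the convexity bound, $\mathrm L_b(s)\ll|b|^{1/2}$ locally uniformly for $\Re(s)>-\frac14$. Since $k\geq4$, the right-hand side converges absolutely in this half-plane. It therefore gives the continuation to $s=0$, and Theorem \ref{main} applies. \qed

\begin{thebibliography}{LLSS}

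\bibitem[BMS]{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).

\bibitem[BZ]{BZ} I. Bernstein and A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).

\bibitem[Bo]{Bo} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., 2000.

\bibitem[BBF]{BBF} B. Brubaker, D. Bump and S. Friedberg, \emph{Weyl group multiple Dirichlet series, Eisenstein series and crystal bases}, Ann. of Math. 173 (2011).

\bibitem[CG]{CG} G. Chinta and P. Gunnells, \emph{Constructing Weyl group multiple Dirichlet series}, J. Amer. Math. Soc. 23 (2010).

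\bibitem[CM]{CM} G. Chinta and J. Mohler, \emph{Sums of L-functions over the rational function field}, arXiv:0706.2735.

\bibitem[D]{D} P. Deligne, \emph{Valeurs de fonctions L et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, Part 2, 1979.

\bibitem[F]{F} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).

\bibitem[FHL]{FHL} S. Friedberg, J. Hoffstein and D. Lieman, \emph{Double Dirichlet series and the $n$-th order twists of Hecke L-series}, Math. Ann. 327 (2003).

\bibitem[GH]{GH} D. Goldfeld and J. Hoffstein, \emph{Eisenstein series of $\frac12$-integral weight and the mean value of real Dirichlet L-series}, Invent. Math. 80 (1985).

\bibitem[Har]{Har} G. Harder, \emph{Eisenstein cohomology of arithmetic groups. The case $\GL_2$}, Invent. Math. 89 (1987).

\bibitem[HC]{HC} Harish-Chandra, \emph{Automorphic forms on semisimple Lie groups}, Lecture Notes in Math. 62, Springer, 1968.

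\bibitem[I]{I} A. Ichino, \emph{On the regularized Siegel-Weil formula}, J. Reine Angew. Math. 539 (2001).

\bibitem[IY]{IY} A. Ichino and S. Yamana, \emph{Periods of automorphic forms: the case of $\GL_{n+1}\times\GL_n$}, Compos. Math. 151 (2015).

\bibitem[JLLS]{JLLS} Y. Jin, J.-S. Li, D. Liu and B. Sun, \emph{Period relations for Rankin-Selberg convolutions for $\GL(n)\times\GL(n)$}, arXiv preprint, 2025.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KMS]{KMS} D. Kazhdan, B. Mazur and C.-G. Schmidt, \emph{Relative modular symbols and Rankin-Selberg convolutions}, J. Reine Angew. Math. 519 (2000).

\bibitem[KP]{KP} D. Kazhdan and S. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).

\bibitem[Ku]{Ku} T. Kubota, \emph{Ein arithmetischer Satz \"uber eine Matrizengruppe}, J. Reine Angew. Math. 222 (1966).

\bibitem[KR]{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel-Weil formula: the first term identity}, Ann. of Math. 140 (1994).

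\bibitem[La]{La} R. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, Springer, 1976.

\bibitem[LLSS]{LLSS} J.-S. Li, D. Liu, F. Su and B. Sun, \emph{Rankin-Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, Sci. China Math. 66 (2023).

\bibitem[LLS]{LLS} J.-S. Li, D. Liu and B. Sun, \emph{Period relations for Rankin-Selberg convolutions for $\GL(n)\times\GL(n-1)$}, Compos. Math. 160 (2024).

\bibitem[LS]{LS} J.-S. Li and J. Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[Sa]{Sa} W. Sawin, \emph{General multiple Dirichlet series from perverse sheaves}, J. Number Theory 262 (2024).

\bibitem[Sch]{Sch} J. Schwermer, \emph{Kohomologie arithmetisch definierter Gruppen und Eisensteinreihen}, Lecture Notes in Math. 988, Springer, 1983.

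\bibitem[Z]{Z} M. Zydor, \emph{Periods of automorphic forms over reductive subgroups}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\end{thebibliography}

\end{document}
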